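\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Wt}{\widetilde{W_n}}
\newcommand{\At}{\widetilde{A_{2n}}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Spin}{Spin}

\title{NOETHER'S PROBLEM FOR DOUBLE COVERS \\ OF ROTATION GROUPS OF TYPE $D_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

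\maketitle

\begin{abstract}
For a field $k$ and a finite group $G$, let $k(G)$ be the field of
invariants of the regular representation. Serre proved that $\Q(G)$ is
not rational for the double covers $\widehat{S_4}$ and $\widehat{S_5}$.
By work of Plans and of Kang and Zhou, this failure disappears after a
quadratic extension of $\Q$. We show that Serre's theorem for
$\widehat{S_4}$ is a case of a general obstruction, attached to an
orthogonal representation whose degree has the least possible $2$-adic
valuation, and that for larger double covers this obstruction survives
every extension of the ground field. Let $n\ge 8$ be a power of $2$ and
let $G$ be the centralizer in $\At$ of a lifting of a fixed-point-free
involution; it is a double cover of the rotation subgroup of the Weyl
group of type $D_n$. We prove that $k(G)$ is not retract rational over
any field $k$ with $\ch k\ne 2$. The unramified Brauer group of $\C(G)$
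is trivial, but its unramified cohomology of degree $n-2$ is not.
\end{abstract}

\section{Introduction}

Let $k$ be a field and $G$ be a finite group. The group $G$ permutes a
set of indeterminates $x_g$ ($g\in G$) by left translation, and $k(G)$
denotes the subfield of $k(x_g:g\in G)$ fixed by this action. Noether's
problem is to decide whether $k(G)$ is $k$-rational, that is, purely
transcendental over $k$.

Two weaker properties of a finitely generated extension $L$ of $k$ are
also of interest. It is stably $k$-rational if it becomes $k$-rational
after finitely many indeterminates are adjoined. It is retract
$k$-rational if it is the fraction field of a $k$-algebra which is a
retract of a localized polynomial ring $k[t_1,\ldots,t_m][1/f]$. Over an
infinite field the first property implies the second, and $k(G)$ is
retract $k$-rational exactly when there is a generic $G$-Galois
extension over $k$ \cite{Sa1}. Each of the three properties passes from
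$k(G)$ to $k'(G)$ for any field $k'\supset k$.

For the symmetric groups the answer to Noether's problem is classical.
For the alternating groups it was found very recently.

\begin{theorem}[Scavia, Tschinkel and Zhang \cite{STZ}] \label{t1.1}
The field $k(A_n)$ is $k$-rational for all $k$ and $n$.
\end{theorem}

Double covers behave differently. Let $\widetilde{A_n}$ be the non-split
double cover of $A_n$ ($n\ge 4$), and let $\widehat{S_n}$ be the double
cover of $S_n$ which contains $\widetilde{A_n}$ and in which
transpositions lift to elements of order $4$.

\begin{theorem}[Serre {\cite[p.~90]{GMS}}, see {\cite[Theorem 1.2]{KZ}}] \label{t1.2}
Neither $\Q(\widehat{S_4})$ nor $\Q(\widehat{S_5})$ is retract
$\Q$-rational.
\end{theorem}

Plans \cite{Pl} showed that both fields become rational when
$\sqrt{-1}$ is adjoined. Kang and Zhou extended this as follows.

\begin{theorem}[Kang and Zhou {\cite[Theorem 1.4]{KZ}}] \label{t1.3}
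Suppose that $\ch k\ne 2,3$ and that $k(\zeta_8)/k$ is cyclic. Then
$k(\widehat{S_4})$ is $k$-rational, and so is $k(\widehat{S_5})$ when
$\ch k=0$.
\end{theorem}

These results make Serre's obstruction look purely arithmetic. One would
like to know what it is an instance of, and whether it can affect larger
double covers over fields such as $\C$. We answer both questions. The
groups $A_n$ and $S_4$ are the rotation subgroups of the Weyl groups of
types $A_{n-1}$ and $B_3$; our examples come from type $D_n$.

\begin{defn} \label{d1.4}
Let $W_n=\{\pm1\}^{n-1}\rtimes A_n$ be the rotation subgroup of the Weyl
group of type $D_n$. It consists of the signed permutation matrices with
an even number of minus signs and an even underlying permutation. Its
action on the $2n$ signed basis vectors embeds it in $A_{2n}$. We denote
by $\Wt$ its preimage in $\At\subset\widehat{S_{2n}}$.
\end{defn}

Our main result is the following.

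\begin{theorem} \label{t1.5}
Let $n\ge 8$ be a power of $2$, and let $G$ be $\Wt$ or a subgroup of
odd index in it. Then $k(G)$ is neither stably nor retract $k$-rational,
for every field $k$ with $\ch k\ne 2$. If $k$ is algebraically closed,
the unramified cohomology group $H^{n-2}_{\nr}(k(G)/k,\Z/2)$ contains a
non-zero symbol.
\end{theorem}

In particular there is no generic $\Wt$-Galois extension over $\C$. The
counterexamples over $\C$ of Saltman \cite{Sa2} and Bogomolov \cite{Bo}
are detected by the unramified Brauer group, and those of Peyre
\cite{Pe} by unramified cohomology of degree $3$. The classes in Theorem
\ref{t1.5} have degrees $6,14,30,\ldots$, and the unramified Brauer
group of $\C(\Wt)$ is zero (Proposition \ref{p5.1}).

Theorem \ref{t1.5} is deduced from a criterion which applies to any
finite group with a central involution. Let $V$ be a representation of
$G$ over $k$ with a non-degenerate invariant quadratic form $q$. Let
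$F\supset k$ be a field with separable closure $F_s$ and absolute Galois
group $\Gamma_F$. A continuous homomorphism $\xi:\Gamma_F\to G$ gives
the twisted space $V_\xi=(V\otimes_kF_s)^{\Gamma_F}$, on which $q$
induces a quadratic form $q_\xi$ over $F$ of the same dimension. If
$g\in G$ has order $e$, a power of $2$, let $N_k(g)$ be the group of
$h\in G$ such that $hgh^{-1}=g^a$, where $\zeta_e\mapsto\zeta_e^a$ is a
$k$-automorphism of $k(\zeta_e)$. For algebraically closed $k$ this is
the centralizer of $g$.

\begin{theorem} \label{t1.6}
Let $k$ be a field with $\ch k\ne 2$, and $G$ be a finite group with a
central element $z$ of order $2$. Let $\nu$ be the greatest common
divisor of the dimensions of the representations of $G$ over $k$ on
which $z$ acts as $-1$. Let $V$ be one of these representations, with a
non-degenerate invariant quadratic form $q$. Suppose that
\begin{enumerate}
\item[{\rm (i)}] $(\dim V)/\nu$ is odd;
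\item[{\rm (ii)}] $q$ is hyperbolic over $k$;
\item[{\rm (iii)}] if a $2$-element $g\in G$ has both $1$ and $-1$ as
eigenvalues on $V$, then $q_\xi$ is hyperbolic for every field
$F\supset k$ and every $\xi:\Gamma_F\to G$ whose image is a $2$-subgroup
of $N_k(g)$.
\end{enumerate}
Then $H^j_{\nr}(k(G)/k,\Z/2)\ne H^j(k,\Z/2)$ for some $j$ with
$2^j\le\dim V$, and $k(G)$ is not retract $k$-rational.
\end{theorem}

Condition (iii) is empty when $z$ is the only involution of $G$. Applied
to the $8$-dimensional representation of \cite[Section 3]{KZ}, the
criterion gives Serre's theorem for $\widehat{S_4}$. It also gives the
classical failure for $C_8$ over $\Q$. It does not settle Noether's
problem for $\widehat{S_n}$ or $\widetilde{A_n}$ themselves when $n$ is
large, and we leave that question open; see Example \ref{e6.3}.

\bigskip

The idea of the proof is to twist $q$ by the generic $G$-extension.
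Condition (iii) makes the twisted form unramified up to a scalar at
every valuation, so its first non-zero cohomological invariant is
unramified. The difficulty with such a class is to show that it is not
zero, since it has no residues to compute. Here condition (i) enters. By
a theorem of Karpenko and Merkurjev it says that a certain central
simple algebra has odd co-index. By theorems of Karpenko and
Zainoulline, an orthogonal involution on such an algebra does not become
hyperbolic when the algebra is split generically.

The ingredients have been used before for other purposes. Reichstein and
Shukla \cite{RS} combined the index formula with Wagner's theorem to
bound the essential dimension of $\widehat{S_n}$ and $\widetilde{A_n}$.
Invariants of generically split hermitian forms are studied by Berhuy
\cite{Ber} and by Hu and Lourdeaux \cite{HL}; there the classes are
unramified relative to the center of the algebra, whereas we need them
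unramified relative to $k$. The use of higher unramified cohomology
against rationality is due to Colliot-Th\'el\`ene and Ojanguren
\cite{CTO}.

Section 2 lists the known results that we need. Theorem \ref{t1.6} is
proved in Section 3. In Section 4 we construct a representation of $\Wt$
of dimension $2^{n-2}$, and in Section 5 we use it to prove Theorem
\ref{t1.5}. Section 6 returns to the double covers of symmetric and
alternating groups.

From now on all fields have characteristic different from $2$, and
$\zeta_e$ is a primitive $e$-th root of unity. We write
$H^j(F)=H^j(F,\Z/2)$. The subgroup $H^j_{\nr}(L/k)$ of $H^j(L)$ consists
of the classes with zero residue at every discrete valuation of $L$
which is trivial on $k$. The powers of the fundamental ideal of the Witt
ring $W(F)$ are written $I^jF$. Standard facts on quadratic forms may be
found in \cite{EKM,La}.

\section{Preliminaries}

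We will use the following six theorems.

\begin{theorem}[Karpenko and Merkurjev {\cite[Theorem 4.4, Remark 4.5]{KM}}] \label{t2.1}
Let $k$, $G$, $z$, $\nu$ be as in Theorem \ref{t1.6}. There are a field
$K\supset k$ and a continuous homomorphism
$\bar\xi:\Gamma_K\to G/\langle z\rangle$ such that the obstruction in
$H^2(K)\subset\Br(K)$ to lifting $\bar\xi$ to $G$ has index $\nu$.
\end{theorem}

\begin{theorem}[Karpenko \cite{K1,K2}, Zainoulline {\cite[Proposition A.1]{Za}}] \label{t2.2}
Let $A$ be a central simple algebra with an orthogonal involution
$\sigma$. If $\deg A/\ind A$ is odd, then $\sigma$ is not hyperbolic
over the function field of the Severi--Brauer variety of $A$.
\end{theorem}

\begin{theorem}[Arason and Pfister {\cite[Chapter X]{La}}; Orlov, Vishik and Voevodsky \cite{OVV}, see {\cite[\S16]{EKM}}] \label{t2.3}
A non-hyperbolic form in $I^jF$ has dimension at least $2^j$. There are
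isomorphisms $e_j:I^jF/I^{j+1}F\to H^j(F)$ sending
$\langle1,-a_1\rangle\otimes\cdots\otimes\langle1,-a_j\rangle$ to the
symbol $(a_1)\cup\cdots\cup(a_j)$.
\end{theorem}

\begin{theorem}[Merkurjev {\cite[Proposition 2.15]{Me}}] \label{t2.4}
If $L$ is retract $k$-rational, then $H^j(k)\to H^j_{\nr}(L/k)$ is
bijective for all $j$.
\end{theorem}

\begin{theorem}[Becher \cite{Be}] \label{t2.5}
Let $(M,\varphi)$ be a non-degenerate quadratic space. If $\End(M)$ is a
tensor product of $d$ quaternion subalgebras, each stable under the
involution adjoint to $\varphi$, then $\varphi$ is similar to a $d$-fold
Pfister form.
\end{theorem}

\begin{theorem}[Wagner {\cite[Lemma 4.3]{Wa}}, see {\cite[Section 3]{RS}}] \label{t2.6}
Let $n\ge 8$ be a power of $2$, $k$ be algebraically closed, and $P$ be
a Sylow $2$-subgroup of $\At$. Every irreducible representation of $P$
over $k$ on which the central involution of $\At$ acts as $-1$ has
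dimension $2^{n-1}$.
\end{theorem}

\section{Proof of Theorem \ref{t1.6}}

Let $\eta:\Gamma_{k(G)}\to G$ be the homomorphism defined by the Galois
extension $k(x_g:g\in G)$ of $k(G)$. Let $b$ be the symmetric bilinear
form with $b(v,v)=q(v)$.

\bigskip

Step 1. \textit{The form $q_\eta$ is not hyperbolic.}

Take $K$ and $\bar\xi$ as in Theorem \ref{t2.1}. The group
$G/\langle z\rangle$ acts by conjugation on $\End(V)$ and commutes with
the involution adjoint to $q$. Twisting by $\bar\xi$ gives a central
simple $K$-algebra $A$ of degree $\dim V$ with an orthogonal involution
$\sigma$. Since $z$ acts on $V$ as $-1$, the Brauer class of $A$ is the
obstruction to lifting $\bar\xi$. Hence $\deg A/\ind A$ is odd by (i).

Let $F$ be the function field of the Severi--Brauer variety of $A$. It
is an infinite field, as $\dim V\ge 2$. Since $F$ splits $A$, the
restriction of $\bar\xi$ to $\Gamma_F$ lifts to some
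$\xi:\Gamma_F\to G$. Then $A\otimes_KF=\End(V_\xi)$ and $\sigma$ is
adjoint to $q_\xi$. By Theorem \ref{t2.2}, $q_\xi$ is not hyperbolic.

Suppose that $q_\eta$ is hyperbolic. Let $R$ be the regular
representation, with function field $k(x_g:g\in G)$. The elements of
$V_\eta$ are the $G$-equivariant rational maps from $R$ to $V$. So there
are equivariant morphisms $f_1,\ldots,f_{\dim V}$ from a dense
$G$-stable open set $R^\circ\subset R$ to $V$ such that $(b(f_i,f_j))$
is the constant Gram matrix of a hyperbolic basis. The $F$-space $R_\xi$
is Zariski dense in $R\otimes_kF_s$, so it contains a point $r$ of
$R^\circ$. The vectors $f_i(r)$ then form a hyperbolic basis of $V_\xi$.
This is a contradiction.

\bigskip

Step 2. \textit{Let $K$ be complete for a discrete valuation trivial on
$k$, with uniformizer $\pi$, and let $\xi:\Gamma_K\to G$. Then $q_\xi$
or $\pi q_\xi$ is Witt equivalent to a diagonal form with unit entries.}

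Write $q_\xi=q_0\perp\pi q_1$, where $q_0$ and $q_1$ are diagonal with
unit entries. The assertion is that one of the residue forms
$\bar q_0$, $\bar q_1$ is zero in the Witt ring of the residue field. An
extension of $K$ of odd degree has odd ramification index and odd
residue degree, and Witt rings inject under extensions of odd degree.
So we may replace $K$ by such an extension, and assume that the image
$D$ of $\xi$ is a $2$-group.

Let $L/K$ be the Galois extension with group $D$ defined by $\xi$, and
$\mathfrak p$ be the maximal ideal of its valuation ring. The extension
is tame. Thus its inertia group is cyclic, generated by an element $g$
of some order $e$, and $g$ acts on $\mathfrak p/\mathfrak p^2$ by a
primitive $e$-th root of unity $\zeta$. The group $D$ acts on
$\langle g\rangle$ as it acts on $\langle\zeta\rangle$, so
$D\subset N_k(g)$. If $g$ has both eigenvalues $1$ and $-1$ on $V$, then
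$q_\xi$ is hyperbolic by (iii), and there is nothing more to prove.

Otherwise consider the lattices $\Lambda_i=(V\otimes_k\mathfrak p^i)^D$
in $V_\xi$. The different of $L/K$ is $\mathfrak p^{e-1}$. Hence
$V\otimes\mathfrak p^i$ and $V\otimes\mathfrak p^{1-e-i}$ are dual for
the $D$-invariant form $\Tr_{L/K}\circ\, b$. On $V_\xi$ this form is
$|D|\,b$, and $|D|$ is a unit. Taking $D$-invariants, we find that
\begin{equation} \label{eq3.1}
\text{the dual of $\Lambda_i$ with respect to $b$ is $\Lambda_{1-e-i}$.}
\end{equation}
Moreover $\Lambda_i/\Lambda_{i+1}$ embeds in the space of $g$-invariants
of $V\otimes(\mathfrak p^i/\mathfrak p^{i+1})$. Therefore
\begin{equation} \label{eq3.2}
\Lambda_i=\Lambda_{i+1}\quad
\text{if $\zeta^{-i}$ is not an eigenvalue of $g$ on $V$.}
\end{equation}

If $e=1$, then $\Lambda_0$ is self-dual. If $e>1$ and $-1$ is not an
eigenvalue, then $\Lambda_{-e/2}=\Lambda_{1-e/2}$ is self-dual. If $1$
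is not an eigenvalue, the dual of $\Lambda_0$ is
$\Lambda_{1-e}=\pi^{-1}\Lambda_1=\pi^{-1}\Lambda_0$, so $\Lambda_0$ is
self-dual for $\pi^{-1}b$. A self-dual lattice has an orthogonal basis
on which the form takes unit values. This proves the assertion.

\bigskip

Step 3. By Step 1 and Theorem \ref{t2.3}, there is an integer $j$ with
$2^j\le\dim V$ such that $q_\eta\in I^jk(G)\setminus I^{j+1}k(G)$. Put
\begin{equation} \label{eq3.3}
u=e_j(q_\eta)\in H^j(k(G)).
\end{equation}
Then $u\ne0$.

Let $K$ be the completion of $k(G)$ at a discrete valuation trivial on
$k$, with residue field $\kappa$. Multiplying a form in $I^jK$ by a
scalar does not change its class modulo $I^{j+1}K$. So, by Step 2, the
image of $u$ in $H^j(K)$ is $e_j(q')$ for a form $q'\in I^jK$ with unit
entries. The classes of forms with unit entries make up a subring
$W(\kappa)$ of $W(K)$, and $\langle\pi\rangle\mapsto1$ defines a ring
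retraction $W(K)\to W(\kappa)$ which maps $I^jK$ into $I^j\kappa$. Hence
$q'\in I^j\kappa$, and $e_j(q')$ is a sum of symbols of units. Its
residue is zero. Thus $u\in H^j_{\nr}(k(G)/k)$.

Over $k(x_g:g\in G)$ the form $q_\eta$ is isometric to $q$, so $u$
vanishes there by (ii). On the other hand $H^j(k)$ injects into the
cohomology of a rational function field over $k$. Hence $u$ does not
come from $H^j(k)$. By Theorem \ref{t2.4}, $k(G)$ is not retract
$k$-rational. \qed

\section{A spin representation of \boldmath{$\Wt$}}

In this section $k$ is algebraically closed and $n\ge8$ is a power of
$2$.

Let $\Omega=\{1,\ldots,n,1',\ldots,n'\}$, and let $U$ be the quadratic
space over $k$ with orthonormal basis $\varepsilon_p$ ($p\in\Omega$). In
the Clifford algebra $C(U)$, the square $x^2$ of a vector is the value
of the quadratic form at $x$. Let $c\mapsto c^*$ be the involution of
$C(U)$ which fixes $U$. The group $\At$ is the preimage of
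$A_{2n}\subset SO(U)$ in $\Spin(U)\subset C(U)^\times$, and its central
involution is $z=-1$.

Let $\iota=(1,1')\cdots(n,n')$. Its eigenspaces $U^+$ and $U^-$ have the
orthonormal bases
\[
a_i=(\varepsilon_i+\varepsilon_{i'})/\sqrt2,\qquad
b_i=(\varepsilon_i-\varepsilon_{i'})/\sqrt2\qquad(1\le i\le n).
\]
The centralizer of $\iota$ in $S_{2n}$ is the group of signed
permutations of the $b_i$, and it acts on the $a_i$ through the
underlying permutations. So $W_n$ is the subgroup which has determinant
$1$ on both $U^+$ and $U^-$. Define
\[
\omega^+=a_1a_2\cdots a_n,\qquad \omega^-=b_1b_2\cdots b_n.
\]
Since $4\mid n$, these elements commute, have square $1$, and are fixed
by $*$. A signed permutation multiplies $\omega^\pm$ by its determinant
on $U^\pm$. Thus $\Wt$ commutes with both. As $\omega^-$ is a lifting of
$\iota$, we also see that $\Wt$ is the centralizer of $\omega^-$ in
$\At$.

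Write $C(U)=\End(S)$, where $\dim S=2^n$. The involution $*$ is adjoint
to a non-degenerate bilinear form $b$ on $S$. This form is symmetric and
not alternating, because the trace of $*$ on $C(U)$ is
\[
\sum_{i=0}^{2n}(-1)^{i(i-1)/2}\binom{2n}{i}=2^n>0.
\]
It is invariant under $\Spin(U)$, whose elements satisfy $c^*c=1$.
Define
\begin{equation} \label{eq4.1}
V=\{s\in S:\omega^+s=\omega^-s=s\},\qquad q(s)=b(s,s).
\end{equation}
The four joint eigenspaces of $\omega^+$ and $\omega^-$ are mutually
orthogonal, and multiplication by $a_1$ and $b_1$ permutes them
transitively. Hence $\dim V=2^{n-2}$ and $q$ is non-degenerate on $V$.
The group $\Wt$ acts on $V$ preserving $q$, and $z$ acts as $-1$.

Now let $\xi:\Gamma_F\to\Wt$. Clifford multiplication is equivariant, so
$S_\xi$ is a module over the Clifford algebra of
$U_\xi=U^+_\xi\perp U^-_\xi$, and vectors act as self-adjoint operators.
A product of an even number of vectors of $U^+_\xi$ and an even number
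of vectors of $U^-_\xi$ commutes with $\omega^\pm$. Hence it preserves
$V_\xi$.

\begin{lemma} \label{l4.1}
If $U^+_\xi$ or $U^-_\xi$ is isotropic, then $q_\xi$ is hyperbolic.
\end{lemma}

\begin{proof}
The isotropic space contains vectors $x,y$ with $x^2=y^2=0$ and
$xy+yx=1$. Then $V_\xi=xyV_\xi\oplus yxV_\xi$. Both summands are totally
isotropic, because $(xy)^*(xy)=yx^2y=0$ and $(yx)^*(yx)=0$.
\end{proof}

\begin{lemma} \label{l4.2}
For every $\xi$, the form $q_\xi$ is similar to an $(n-2)$-fold Pfister
form.
\end{lemma}

\begin{proof}
Choose orthogonal bases $x_1,\ldots,x_n$ of $U^+_\xi$ and
$y_1,\ldots,y_n$ of $U^-_\xi$. Consider the monomials $x_Iy_J$, where
$I$ and $J$ are subsets of $\{1,\ldots,n-1\}$ of even size. They are
indexed by an $\F_2$-space of dimension $2(n-2)$. Each has a non-zero
scalar square and is an eigenvector of $*$. The commutator of $x_Iy_J$
and $x_{I'}y_{J'}$ is $(-1)^{|I\cap I'|+|J\cap J'|}$, and this
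alternating pairing is non-degenerate because $n-1$ is odd. A symplectic
basis therefore decomposes the span of these monomials as a tensor
product of $n-2$ quaternion algebras stable under $*$. This simple
algebra acts on $V_\xi$ and has the same dimension as $\End(V_\xi)$, so
the two are isomorphic. Apply Theorem \ref{t2.5}.
\end{proof}

\section{Proof of Theorem \ref{t1.5}}

Stable and retract rationality persist when $k$ is enlarged, so we may
assume that $k$ is algebraically closed. The group $G$ contains $z$,
since its index in $\Wt$ is odd. We check the conditions of Theorem
\ref{t1.6} for the quadratic space $(V,q)$ of Formula \eqref{eq4.1}.
Condition (ii) holds because $\dim V$ is even.

\bigskip

Step 1. \textit{Condition} (i).

We have $|W_n|=2^{n-2}n!$, so
\[
[\At:\Wt]=2\cdot\bigl(1\cdot3\cdot5\cdots(2n-1)\bigr).
\]
Thus $[\At:G]$ is twice an odd number. Let $M$ be a representation of
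$G$ on which $z$ acts as $-1$. Induce $M$ to $\At$ and restrict to a
Sylow $2$-subgroup. By Theorem \ref{t2.6}, $[\At:G]\dim M$ is divisible
by $2^{n-1}$. Hence $2^{n-2}$ divides $\dim M$, and
$\nu=2^{n-2}=\dim V$.

\bigskip

Step 2. \textit{Condition} (iii).

Let $g\in G$ be a $2$-element with both eigenvalues $1$ and $-1$ on $V$,
and let $w$ be its image in $W_n$. Then $w\ne1,\iota$, because $\pm1$
and $\pm\omega^-$ act on $V$ as scalars. Let $\xi:\Gamma_F\to G$ have as
image a $2$-group which centralizes $g$, and let $D$ be the image of
this group in $W_n$. We must show that $q_\xi$ is hyperbolic.

\bigskip

\textit{Case} 1. $w^2\ne1$.

Then $w$ has an eigenvalue other than $\pm1$ on $U^+$ or on $U^-$. The
corresponding eigenspace is totally isotropic and stable under $D$. Its
twist is a non-zero totally isotropic subspace of $U^+_\xi$ or of
$U^-_\xi$. Apply Lemma \ref{l4.1}.

\bigskip

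\textit{Case} 2. $D$ is not transitive on the $n$ pairs $\{i,i'\}$.

Then $D$ has at least two orbits on $a_1,\ldots,a_n$, so it fixes a
plane in $U^+$ pointwise. This plane contains a non-zero isotropic
vector, since $k$ is algebraically closed. Hence $U^+_\xi$ is isotropic,
and Lemma \ref{l4.1} applies again.

\bigskip

\textit{Case} 3. $w^2=1$ and $D$ is transitive on the pairs.

The set of pairs on which $w$ acts as the identity is stable under $D$.
So is the set of pairs on which $w$ acts as $\iota$. Neither set
contains all the pairs, so both are empty. It follows that the
four-group $B=\{1,\iota,w,\iota w\}$ acts freely on $\Omega$. It has
$n/2\ge4$ orbits, which $D$ permutes transitively.

Let $\chi_0=1,\chi_1,\chi_2,\chi_3$ be the characters of $B$, numbered
so that $\chi_1(\iota)=1$. For $p\in\Omega$ define
\[
u_{p,i}=\frac12\sum_{\gamma\in B}\chi_i(\gamma)\,\varepsilon_{\gamma p}
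\quad(0\le i\le3),\qquad
t_p=u_{p,1}u_{p,2}u_{p,3}\in C(U).
\]
As $p$ runs over representatives of the $B$-orbits, the $u_{p,i}$ form
an orthonormal basis of $U$, with $u_{p,0},u_{p,1}\in U^+$ and
$u_{p,2},u_{p,3}\in U^-$. Replacing $p$ by $\gamma p$ multiplies
$u_{p,i}$ by $\chi_i(\gamma)$. Since $\chi_1\chi_2\chi_3=1$, both
$u_{p,0}$ and $t_p$ depend only on the orbit $Bp$.

Let $U_0\subset U^+$ be the span of the $u_{p,0}$, and let
$t:U_0\to C(U)$ be the linear map with $t(u_{p,0})=t_p$. Since $D$
commutes with $B$, an element $\delta\in D$ sends $u_{p,i}$ to
$u_{\delta p,i}$. So $t$ is $D$-equivariant. We have $t_p^2=-1$ and
$t_p^*=-t_p$. The $t_p$ for distinct orbits anticommute, and each $t_p$
anticommutes with $U_0$. Hence, after twisting, for all
$x,y\in(U_0)_\xi$,
\begin{equation} \label{eq5.1}
t(x)t(y)+t(y)t(x)=-(xy+yx),\qquad t(x)y=-y\,t(x),\qquad t(x)^*=-t(x).
\end{equation}
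The products $xy$ and $x\,t(y)$ are even in $U^+$ and even in $U^-$, so
they preserve $V_\xi$.

The space $(U_0)_\xi$ is the twist of a transitive permutation
representation of a $2$-group. It is therefore a separable extension $E$
of $F$ of degree $n/2$, with the quadratic form
$\alpha\mapsto\Tr_{E/F}(\alpha^2)$, and $E$ is reached from $F$ by
successive quadratic extensions. Since $n/2\ge4$, there are quadratic
extensions
\[
F\subset E_1=F(\sqrt a)\subset E_2=E_1(\sqrt\beta)\subset E .
\]
The planes $E_1$ and $E_1\sqrt\beta$ are orthogonal for the trace form.
Their determinants modulo squares are $a$ and $aN(\beta)$, where
$N=N_{E_1/F}$. Choose an orthogonal basis $x_1,x_2$ of the first plane
and an orthogonal basis $x_3,x_4$ of the second. In the Clifford algebra
of $U_\xi$ put
\[
c_i=x_i^2\in F^\times,\qquad
s_1=x_1x_2,\quad s_2=x_3x_4,\qquad
r_1=c_1^{-1}x_1t(x_1),\quad r_2=c_3^{-1}x_3t(x_3).
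\]
Then $c_1c_2\equiv a$ and $c_3c_4\equiv aN(\beta)$ modulo squares. By
Formula \eqref{eq5.1},
\[
r_i^2=1,\qquad r_i^*=r_i,\qquad r_1r_2=r_2r_1,\qquad
s_ir_i=-r_is_i,\qquad s_ir_j=r_js_i\quad(i\ne j).
\]

Let $V'\subset V_\xi$ be the subspace fixed by $r_1$ and $r_2$. The four
joint eigenspaces of these self-adjoint operators are mutually
orthogonal, and they are $V'$, $s_1V'$, $s_2V'$, $s_1s_2V'$. Since
$s_1^*s_1=c_1c_2$ and $s_2^*s_2=c_3c_4$, we get
\[
q_\xi\simeq (q_\xi|_{V'})\otimes\langle1,a\rangle\otimes
\langle1,aN(\beta)\rangle .
\]
As $\sqrt{-1}\in F$, the form $\langle1,a\rangle$ is isometric to the
norm form of $E_1/F$. It represents $N(\beta\sqrt a)=-aN(\beta)$. So the
Pfister form $\langle1,a\rangle\otimes\langle1,aN(\beta)\rangle$ is
isotropic, hence hyperbolic. Thus $q_\xi$ is hyperbolic.

\bigskip

Step 3. By Theorem \ref{t1.6}, $k(G)$ is not retract $k$-rational, and
hence not stably $k$-rational. By Step 1 of Section 3, the generic twist
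$q_\eta$ is not hyperbolic. By Lemma \ref{l4.2} it is similar to an
$(n-2)$-fold Pfister form. It does not lie in $I^{n-1}k(G)$, since its
dimension is less than $2^{n-1}$. So the non-zero unramified class of
Formula \eqref{eq3.3} has degree $n-2$ and is a symbol. \qed

\bigskip

The Brauer group does not detect these examples.

\begin{prop} \label{p5.1}
Let $n\ge8$ be a power of $2$. The group $\Wt$ is perfect, and the
unramified Brauer group of $\C(\Wt)$ is trivial.
\end{prop}

\begin{proof}
Write $W_n=T\rtimes A_n$, where $T\subset\F_2^n$ is the space of vectors
of even weight. The group $W_n$ is perfect, and $z$ is the commutator of
$b_1b_2$ and $b_2b_3$. So $\Wt$ is perfect, and $H_2(\Wt,\Z)$ is a
subgroup of index $2$ in $H_2(W_n,\Z)$.

The order of $H_2(W_n,\Z)$ is at most the product of the orders of
$H_2(A_n,\Z)$, $H_1(A_n,T)$ and $(\Lambda^2T)_{A_n}$. The first group
has order $2$. The second is zero by the exact sequence
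\[
H_2(A_{n-1},\F_2)\to H_2(A_n,\F_2)\to H_1(A_n,T)\to H_1(A_{n-1},\F_2)=0,
\]
in which the first map is onto because $\widetilde{A_n}$ does not split
over $A_{n-1}$. For the third, let $v_{ij}\in T$ have support $\{i,j\}$.
An $A_n$-invariant alternating form on $T$ is determined by its values
at $(v_{12},v_{23})$ and $(v_{12},v_{34})$. The latter value is zero,
since $v_{34}+v_{45}+v_{35}=0$. So the third group has order at most
$2$. It follows that $|H_2(\Wt,\Z)|\le2$.

A product of two disjoint transpositions in $A_n$ acts on $\Omega$ as a
product of four, so it lifts to an element of order $2$. Hence the
double cover splits over $A_n$, and $A_n$ is a retract of $\Wt$. Thus
the restriction $H^2(\Wt,\C^\times)\to H^2(A_n,\C^\times)$ is bijective.
The non-zero class stays non-zero on the four-group in $A_4$. By
Bogomolov's theorem \cite{Bo}, the unramified Brauer group consists of
the classes in $H^2(\Wt,\C^\times)$ which vanish on all abelian
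subgroups. So it is trivial.
\end{proof}

\section{Other double covers}

We first show how two known arithmetic results follow from Theorem
\ref{t1.6}. If $z$ is the only involution of $G$, then it is a power of
every non-trivial $2$-element. Such an element cannot have the
eigenvalue $1$ on $V$, so only conditions (i) and (ii) need checking.

\begin{example} \label{e6.1}
Let $G=\widehat{S_4}$. It is the binary octahedral group, a group of
elements of reduced norm $1$ in the quaternion algebra
$\mathbb H=(-1,-1)_{\Q(\sqrt2)}$. Left multiplication makes $\mathbb H$
an $8$-dimensional representation over $\Q$, with the invariant form
\[
q=\Tr_{\Q(\sqrt2)/\Q}\circ\Nrd\simeq
\langle1,1,1,1\rangle\otimes\langle1,2\rangle\simeq8\langle1\rangle .
\]
Let $k$ be the function field of the quadric $q=0$ over $\Q$, and
$V=\mathbb H\otimes_\Q k$. The Pfister form $q$ is hyperbolic over $k$,
which is (ii). By the subform theorem of Cassels and Pfister,
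$4\langle1\rangle$ remains anisotropic over $k(\sqrt2)$. So $V$ is a
division algebra. It is spanned by a Sylow $2$-subgroup $Q_{16}$ of $G$,
so it is isomorphic to $k[Q_{16}]/(1+z)$. Hence $\nu=8$, which is (i).
Therefore $k(\widehat{S_4})$ is not retract $k$-rational, and
$\Q(\widehat{S_4})$ is not retract $\Q$-rational. This is the first half
of Theorem \ref{t1.2}.
\end{example}

\begin{example} \label{e6.2}
Let $G=C_8$, $k=\Q(\sqrt{-3})$ and $V=k[X]/(X^4+1)$, with orthonormal
basis $1,X,X^2,X^3$. Since $V$ is a field, $\nu=4$. Since $-1$ is a sum
of two squares in $k$, the form $4\langle1\rangle$ is hyperbolic. So
$k(C_8)$ and $\Q(C_8)$ are not retract rational, as is well known
\cite{Sa1}.
\end{example}

In both examples condition (i) is lost when $\zeta_8$ is adjoined,
because $V$ decomposes. The representation of Section 4 has minimal
dimension even over an algebraically closed field. This is why no
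analogue of Theorem \ref{t1.3} holds for $\Wt$.

\begin{example} \label{e6.3}
Let $G=\At$, where $n\ge8$ is a power of $2$ and $k$ is algebraically
closed. The half-spin representation
$S'=\{s\in S:\omega^+\omega^-s=s\}$ has dimension $2^{n-1}$. It
satisfies (i) by Theorem \ref{t2.6}, and it satisfies (ii). But (iii)
fails for $g=\omega^-$, whose centralizer is $\Wt$.

Indeed, $S'$ is the orthogonal sum of $V$ and the $(-1)$-eigenspace of
$\omega^-$. Put $F=k(\Wt)((\pi))$. Multiply the generic homomorphism
$\eta$ by the character of $F(\sqrt\pi)/F$ with values in
$\langle\omega^-\rangle$. The resulting twist of $S'$ has the
anisotropic form $q_\eta$ as its first residue form, so it is not
hyperbolic. Thus the form which proves Theorem \ref{t1.5} also prevents
the same argument from applying to $\At$. Whether $\C(\At)$ is retract
rational is not decided here.
\end{example}

\renewcommand{\refname}{\centering References}
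\end{document}
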